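\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{parskip}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\us}{\bar u}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}

\begin{document}
\title{The inverse-square law of fluid memory for a settling particle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
According to the Maxey--Riley equation, a settling sphere approaches its terminal velocity like $t^{-1/2}$. Formal expansions and simulations, going back to Sano and to Lawrence and Mei, indicate that the memory of a real fluid fades like $t^{-2}$ instead. We prove this inverse-square law for the three-dimensional Navier--Stokes equations coupled to a free rigid sphere. The velocity of the sphere is $U-W/(4\pi\rho_f|U|^3t^2)+o(t^{-2})$, where $U$ is the terminal velocity, $W$ the net weight and $\rho_f$ the fluid density. The formula holds at any Reynolds number, for every initially localized motion that converges to a vertical steady fall without neutral modes. For a sphere of small net weight released from rest, we verify these hypotheses, so that the law is unconditional. We also obtain the corresponding law for a towed body of arbitrary shape.
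\end{abstract}

\section{Introduction}

A particle that accelerates in a viscous fluid sheds vorticity, and this vorticity keeps acting on it long afterwards. Boussinesq \cite{Bou} and Basset \cite{Bas} computed the resulting memory force in creeping flow. Their expression is part of the Maxey--Riley (MR) equation \cite{MR}, the standard model for inertial particles. For a sphere of radius $a$ and mass $m_p$ released from rest in a still fluid, the model reads
\begin{equation}\label{MR}
\Big(m_p+\frac{m_f}{2}\Big)\dot\ell=(m_p-m_f)g-6\pi\rho_f\nu a\Big(\ell+a\int_0^t\frac{\dot\ell(s)}{\sqrt{\pi\nu(t-s)}}\,ds\Big).
\end{equation}
Here $\ell$ is the velocity of the sphere, $m_f$ the displaced mass, $\rho_f$ the fluid density, $\nu$ the kinematic viscosity and $g$ gravity.

Provencher Langlois, Farazmand and Haller \cite{PFH} showed that the memory term makes relaxation in the MR equation algebraic in a general ambient flow. Their two relaxation functions decay like $t^{-3/2}$ and $t^{-1/2}$. The second governs settling: the solution of \eqref{MR} behaves like $U(1-a/\sqrt{\pi\nu t})$, where $U$ is its terminal velocity. We ask what the rate is in the Navier--Stokes system that the model approximates.

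The expected answer is different, because \eqref{MR} ignores the transport of vorticity away from the particle. By matched expansions at small Reynolds number, Sano \cite{Sano} found that the drag on an impulsively started sphere relaxes like $t^{-2}$. This tail is built into the memory kernel of Mei and Adrian \cite{MA}; see also Lovalenti and Brady, with the appendix by Hinch \cite{LB}. Some simulations suggested a final exponential stage \cite{Mei}. Lawrence and Mei \cite{LM} then argued that $t^{-2}$ is correct at any finite Reynolds number: the wake ends in a sink, whose flow has strength of order $(|U|t)^{-2}$ at the body. A recent account, with new computations, is \cite{LKS}.

The mathematical theory has not reached this law. For a towed body, convergence to the steady flow is Finn's starting problem \cite{Finn}. It was solved at small Reynolds number by Galdi, Heywood and Shibata \cite{GHS}, and refined or extended in \cite{Tak1,Tak2,GH,Pal}. To our knowledge, none of the rates in these works is faster than $t^{-1}$. For a free sphere, Hishida \cite{His} proved the stability of small steady motions, with rate $t^{-1/2}$. For steady flows that are not small, stability has been deduced from spectral assumptions \cite{Saz,DN}.

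We prove that a sphere settling in a Navier--Stokes fluid obeys
\begin{equation}\label{lawdim}
\ell(t)=U-\frac{(m_p-m_f)\,g}{4\pi\rho_f|U|^3}\,\frac1{t^2}+o(t^{-2}),
\end{equation}
where $U$ is now the true terminal velocity. Theorem \ref{main} gives \eqref{lawdim}, with no smallness assumption, whenever a localized initial flow converges to a vertical steady fall without neutral modes. Theorem \ref{towed} treats the towed body of Sano and of Lawrence and Mei. Theorem \ref{global} supplies the convergence, in particular for a sphere of small net weight released from rest. The exponent and the constant in \eqref{lawdim} are those that the sink picture of \cite{LM} predicts. Our contribution is the proof.

\section{Preliminaries}

\subsection{The equations in dimensionless variables}

We measure length, time and force in units of $a$, $a^2/\nu$ and $\rho_f\nu^2$. The speed of the sphere is then its Reynolds number. The parameters are $\varrho=m_p/m_f>0$ and the net weight $W=(m_p-m_f)g/(\rho_f\nu^2)$. Let $h(t)=\int_0^t\ell$ be the center of the sphere and let $x$ denote position relative to $h(t)$. The sphere occupies the unit ball $B$ and the fluid occupies $\Omega=\R^3\setminus\overline B$. The velocity $u$, measured relative to the fluid at infinity, satisfies
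\begin{equation}\label{NS}
\begin{gathered}
\partial_tu+(u-\ell)\cdot\nabla u=\Delta u-\nabla P,\quad \nabla\cdot u=0\ \text{ in }\Omega,\qquad u=\ell+\omega\times x\ \text{ on }\overline B,\\
\frac{4\pi\varrho}{3}\,\dot\ell=W+\int_{\partial B}\Sigma n,\qquad \frac{8\pi\varrho}{15}\,\dot\omega=\int_{\partial B}x\times\Sigma n .
\end{gathered}
\end{equation}
Here $\Sigma=2\mathbb Du-PI$, $\mathbb D$ is the symmetric gradient, and $n$ points into the fluid. We regard $u$ as a solenoidal field on $\R^3$, so that $\ell(t)=u(0,t)$.

\subsection{Mild solutions}

We write $\|\cdot\|_r$ for the $L^r(\R^3)$ norm, $C_0$ for the continuous fields vanishing at infinity, $B_R=\{|x|<R\}$, and $\lesssim$ for inequality up to a constant. For $1<r<\infty$, let $X^r$ consist of the solenoidal fields in $L^r(\R^3)$ that are rigid on $B$. Set
\[
D^r=\{\phi\in X^r\cap W^{1,r}(\R^3):\phi|_\Omega\in W^{2,r}(\Omega)\},
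\]
\[
(v,\phi)=\int_\Omega v\cdot\phi+\varrho\int_Bv\cdot\phi,\qquad
\mathfrak a(v,\phi)=-\int_\Omega v\cdot\Delta\phi-2\int_{\partial B}v\cdot(\mathbb D\phi)n .
\]
On $\partial B$, $v$ stands for its rigid part and $\mathbb D\phi$ is taken from the fluid side. If $v\in X^r\cap W^{1,r}$, then $\mathfrak a(v,\phi)=2\int\mathbb Dv:\mathbb D\phi$. We use the following known result.

\begin{theorem}[Ervedoza, Maity \& Tucsnak \cite{EMT}; Hishida \cite{His}]\label{semi}
Let $1<r<\infty$. The pairing $(\cdot,\cdot)$ identifies the dual of $X^r$ with $X^{r'}$. Define $A:D^r\to X^r$ by $(v,A\phi)=\mathfrak a(v,\phi)$. Its adjoint is the same operator on $X^{r'}$, and $-A$ generates an analytic semigroup $T(t)$, consistent in $r$, such that
\[
\|T(t)\phi\|_{W^{1,r}}\lesssim t^{-1/2}\|\phi\|_r\quad(0<t\le1),\qquad \|T(t)\phi\|_{2r}\lesssim t^{-3/(4r)}\|\phi\|_r\quad(t>0).
\]
\end{theorem}

For a tensor field $G$, define $S(t)G$ by $(S(t)G,\phi)=\int_\Omega G:\nabla T(t)\phi$. Duality, analyticity and the Gagliardo--Nirenberg inequality give, on bounded time intervals,
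\begin{equation}\label{S}
\|S(t)G\|_r\lesssim t^{-1/2}\|G\|_r,\qquad
\|\partial_t^jS(t)G\|_{C^\theta}\lesssim t^{-j-\frac{11}{16}-\frac\theta2}\|G\|_8\quad(j=0,1;\ \theta=0,\tfrac14).
\end{equation}
The second bound also holds for $T(t)$, with $3/16$ in place of $11/16$.

\begin{definition}
A \emph{solution with flux $G$} on a time interval $J$ is a continuous solenoidal field $v$ on $\R^3\times J$, rigid on $B$, such that
\begin{equation}\label{weak}
\frac{d}{dt}(v,\phi)+\mathfrak a(v,\phi)=\int_\Omega G:\nabla\phi
\end{equation}
for all compactly supported $\phi$ in the spaces $D^r$. It is \emph{mild} if $v,G\in L^\infty_{\rm loc}(J;L^r)$ for some $r\in(1,\infty)$.
\end{definition}

By density, a mild solution can be tested with time-dependent elements of $D^{r'}$. Testing with $T(t-s)\phi$ gives the equivalent integral equation
\begin{equation}\label{duh}
v(t)=T(t-t_0)v(t_0)+\int_{t_0}^tS(t-s)G(s)\,ds .
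\end{equation}
With the convention $(b\otimes c):\nabla\phi=b\cdot(c\cdot\nabla)\phi$, system \eqref{NS} is \eqref{weak} for $u$, with $G=u\otimes(u-\ell)$ and with $W\cdot\phi(0)$ added on the right.

\subsection{Set-up and assumptions}

Given $U\ne0$, let $e=U/|U|$ and let $L=\{-se:s\ge0\}$ be the axis of the wake. Define
\[
\sigma(x)=(1+|x|)^{1/2}+\operatorname{dist}(x,L).
\]
This function is $\frac32$-Lipschitz, and it is subadditive because $L$ is a convex cone. Since $|\{\sigma\le\lambda\}|\lesssim\lambda^4$, we have $\sigma^{-1}\in L^r$ for $r>4$.

\begin{description}
\item[(H1)] $\us$ is a \emph{steady fall}: a time-independent solution of \eqref{NS} whose velocity $U=\us(0)$ is nonzero and parallel to $W$, and which satisfies $|\us|\lesssim\sigma^{-2}$.
\end{description}

The last condition is the classical wake bound $|\us|\lesssim(1+|x|)^{-1}(1+|x|+x\cdot e)^{-1}$; see \cite{Finn,Bab} and \cite[Chapter X]{Gal}.

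The perturbation $v=u-\us$ is a solution with flux $F-v\otimes\ell$, where
\begin{equation}\label{F}
\ell=U+v(0,t),\qquad F=\cL v+v\otimes v,\qquad \cL v=v\otimes\us+\us\otimes\big(v-v(0,t)\big).
\end{equation}
We call $u$ a mild solution of \eqref{NS} if $v$ is mild. The \emph{linearized problem} is \eqref{weak} with flux $\cL v-v\otimes U$. We call $\lambda\in\mathbb C$ an \emph{eigenvalue} if this problem has a nonzero solution $e^{\lambda t}\varphi(x)$ with $\varphi=O(|x|^{-\epsilon})$ for some $\epsilon>0$.

\begin{description}
\item[(H2)] There is no eigenvalue with $\operatorname{Re}\lambda=0$.
\end{description}

We call $\us$ \emph{stable} if there is no eigenvalue with $\operatorname{Re}\lambda\ge0$. Neither condition requires a spectral gap.

\begin{remark}
Every constant field $c$ solves the linearized problem, since $\mathfrak a(c,\phi)=0$ and $\int_\Omega(\us-U)\cdot\nabla(c\cdot\phi)=0$. This is Galilean invariance: a free sphere is carried along by a uniform stream. It explains why no drag coefficient appears in \eqref{lawdim}.
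\end{remark}

\section{Asymptotic behavior}

For a given trajectory $h$, put
\[
\vartheta(x,t)=\sigma(x+h(t))+\sqrt t .
\]
At the sphere, $\vartheta$ is of order $t$. At the point of release, where the wake ends, it is of order $\sqrt t$.

\begin{theorem}\label{main}
Assume (H1) and (H2), and let $2<p<3$. Let $u\in C([0,\infty);L^p\cap C_0)$ be a mild solution of \eqref{NS} such that $u(x,0)=o(|x|^{-2})$ and $u(t)\to\us$ in $L^p\cap C_0$. Then:
\begin{enumerate}
\item[(i)] $|u(x,t)-\us(x)|\le C\vartheta(x,t)^{-2}$ for all $x\in\R^3$ and $t\ge0$.
\item[(ii)] As $t\to\infty$, $t^2(u(x,t)-\us(x))\to-W/(4\pi|U|^3)$, locally uniformly in $x$. In particular,
\begin{equation}\label{law}
\ell(t)=U-\frac{W}{4\pi|U|^3}\,\frac1{t^2}+o(t^{-2}).
\end{equation}
\end{enumerate}
\end{theorem}

Increasing $p$ only weakens the hypothesis. We therefore fix $p\in[8/3,3)$ and write
\[
\|\cdot\|_*=\|\cdot\|_p+\|\cdot\|_\infty,\qquad \kappa=\tfrac12(3/p-1)\in(0,\tfrac1{16}].
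\]
By (H1),
\begin{equation}\label{tail}
\|\us\,\mathbf 1_{|y|\ge R}\|_*\lesssim R^{2/p-1}\le R^{-\kappa}\qquad(R\ge1).
\end{equation}
The proof has four steps.
\begin{description}
\item[Step 1.] We show that free diffusion of the initial perturbation produces a uniform stream of size $t^{-2}$ at the sphere.
\item[Step 2.] We show that, far from the sphere, the perturbation is close to this free evolution.
\item[Step 3.] We show that rescaled perturbations converge to solutions of the linearized problem, and that (H2) leaves only one possible limit.
\item[Step 4.] We apply Step 3 twice, first to prove (i) by contradiction and then to identify the limit in (ii).
\end{description}
Deriving an estimate from compactness and a Liouville theorem is a familiar device in regularity theory; see, e.g., \cite{Sim}.

\subsection{The free evolution}

\begin{lemma}\label{free}
Let $\us$ satisfy (H1), except that $W$ need not be parallel to $U$. Then $|e^{t\Delta}\us(\xi)|\lesssim(\sigma(\xi)+\sqrt t)^{-2}$. If $t\to\infty$ and $\xi/t\to\gamma e$ with $\gamma>0$, then
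\[
t^2\,e^{t\Delta}\us(\xi)\to\frac{(3e\otimes e-I)W}{8\pi|U|\gamma^2}.
\]
\end{lemma}
\begin{proof}
See Appendix \ref{appfree}.
\end{proof}

\subsection{Estimates far from and near the sphere}

In this subsection, $\ell$ is any continuous function with $|\ell|\le K$, $h=\int_0^t\ell$, and $v$ is any mild solution with flux $F-v\otimes\ell$ on an interval starting at $0$. We do not assume \eqref{F}. For $s\le t$, the parabolic distance between $(x,t)$ and $(y,s)$ in the laboratory frame is
\[
d=|x+h(t)-y-h(s)|+\sqrt{t-s}.
\]
We denote its value at $y=0$ by $d_s$, and set
\[
H(x,t)=\big(e^{t\Delta}v(\cdot,0)\big)(x+h(t)),\qquad
\cI[f](x,t)=\int_0^t\!\!\int_{\R^3}\frac{f(y,s)}{d^4}\,dy\,ds,
\]
and $\mu(s)=\sup_{B_2}(|v|+|F|)(\cdot,s)$. Let $m$ be one of the weights
\begin{equation}\label{weights}
1,\qquad(1+\sqrt t)^{-9/8},\qquad\vartheta^{-2}+\eta\quad(0\le\eta\le1).
\end{equation}
Suppose that, for a constant $N$ and functions $b,E\ge0$,
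\begin{equation}\label{hyp}
|v|+|F|\le Nm,\qquad|F|\le Nbm+E,\qquad\sup_s\|b(s)\|_*\le K .
\end{equation}

\begin{lemma}\label{far}
For $|x|\ge3$, with constants depending only on $K$ and $p$,
\begin{align}
|v-H|(x,t)&\lesssim\cI[|F|]+\int_0^t\frac{\mu(s)\,ds}{(1+d_s)^3}+\frac{\mu(0)}{(1+d_0)^3}+\frac{\mu(t)}{(1+|x|)^3},\label{rep}\\
|v-H|(x,t)&\lesssim Nm(x,t)\big(|x|^{-\kappa}+\beta(x,t)\big)+\cI[E],\label{key}
\end{align}
where $\beta(x,t)=\sup\{\|b(s)\mathbf 1_{|y|\ge|x|/2}\|_*:(t-|x|)_+\le s\le t\}$. Moreover, for all $x$,
\begin{equation}\label{E}
\cI\big[(1+s)^{-3/2}\vartheta^{-2}\big](x,t)\lesssim(1+t)^{-1/4}\vartheta(x,t)^{-2}.
\end{equation}
\end{lemma}
\begin{proof}
See Appendix \ref{appfar}.
\end{proof}

\begin{lemma}\label{near}
For $R\ge2$ and $t_0\ge2$, the space-time $C^{1/4}$ norm of $v$ on $B_R\times[t_0-1,t_0]$ is at most $C(R,K,\varrho)\,Nm(0,t_0)$.
\end{lemma}
\begin{proof}
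See Appendix \ref{appnear}.
\end{proof}

\subsection{Rescaled limits}

Here $\us$ is either a steady fall or the rest state $\us=0$, $U=0$. The interval $J$ is either $\R$ or $\R_-=(-\infty,0]$.

\begin{lemma}\label{limit}
Let $t_n\to\infty$. Let $v_n,F_n,\ell_n,m_n,N_n,b_n,E_n$ satisfy the assumptions of the preceding subsection on $(t_n+J)\cap[0,\infty)$, with a common $K$. Put $M_n=N_nm_n(0,t_n)$. Suppose that, at time $t_n+s$ and locally uniformly in $(x,s)\in\R^3\times J$,
\[
\ell_n\to U,\quad\big\|b_n-|\us|\big\|_*\to0,\quad\frac{F_n-\cL v_n}{M_n}\to0,\quad\frac{\cI[E_n]}{M_n}\to0,\quad\frac{H_n}{M_n}\to c,
\]
where $c$ is a constant vector. Then a subsequence of $v_n(x,t_n+s)/M_n$ converges locally uniformly to a solution $w$ of the linearized problem on $J$, and $|w-c|\lesssim(1+|x|)^{-\kappa}$.
\end{lemma}
\begin{proof}
The functions $\vartheta$ and $1+\sqrt t$ are $2$-Lipschitz with respect to $d$ and exceed $\sqrt t$. Hence $m_n(x,t_n+s)/m_n(0,t_n)\to1$ locally uniformly. Lemma \ref{near} and the Arzel\`a--Ascoli theorem give a limit $w$, with $|w|\le1$. Equation \eqref{weak} passes to the limit because its test fields have compact support. The bound on $w-c$ is the limit of \eqref{key}, by \eqref{tail}.
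\end{proof}

Let $\cB(J)$ be the space of complex solutions of the linearized problem on $J$ that satisfy $|w|\le C(1+|x|)^{-\epsilon}$ for some $C,\epsilon>0$. We equip it with the supremum norm.

\begin{prop}\label{liouville}
If (H1) and (H2) hold, then $\cB(\R)=\{0\}$. If $\us$ is a stable steady fall or the rest state, then $\cB(\R_-)=\{0\}$.
\end{prop}
\begin{proof}
Each $w\in\cB(J)$ is bounded in some $L^r$ with $r<\infty$, so it is mild. For the rest state, $w(t)=T(\tau)w(t-\tau)$ tends to zero in $L^{2r}$ as $\tau\to\infty$, by Theorem \ref{semi}. Thus $w=0$.

For a steady fall, apply \eqref{key} with $m=1$, $b=|\us|$ and $E=0$, and let the initial time tend to $-\infty$. The $L^r$ bound gives $H\to0$, and therefore
\[
|w(x,t)|\le C_1(1+|x|)^{-\kappa}\sup|w|,
\]
with $C_1$ independent of $w$. Together with Lemma \ref{near}, this yields a compactness property: every bounded sequence in $\cB(J)$ has a subsequence that converges to an element of $\cB(J)$, uniformly on $\R^3\times J'$ for each compact $J'\subset J$.

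Suppose that $0\ne w\in\cB(\R)$. We extract a single frequency, following an idea of Beurling \cite{Beu}. Choose $x_0$ with $w(x_0,\cdot)\not\equiv0$, and a point $\lambda\in\R$ in the support of its Fourier transform. Let $\hat\chi_n\in C_c^\infty(\lambda-\frac1n,\lambda+\frac1n)$ equal $1$ near $\lambda$. The time convolution $\chi_n*w$ is a nonzero element of $\cB(\R)$. Normalizing it and shifting time, we get $w_n$ with $\sup|w_n|=1$ and $\|w_n(\cdot,0)\|_\infty\ge\frac12$. A subsequence has a nonzero limit in $\cB(\R)$. At each $x$, this limit is a bounded function of $t$ with Fourier support in $\{\lambda\}$. It therefore equals $e^{i\lambda t}\varphi(x)$, contradicting (H2).

Now let $\us$ be stable. On the unit ball of $\cB(\R_-)$ we have $\|w(t)\|_\infty\to0$ uniformly as $t\to-\infty$. Otherwise, time shifts and the same compactness would produce a nonzero element of $\cB(\R)$. The unit ball is thus compact in the supremum norm, so $\cB(\R_-)$ is finite-dimensional. The shifts $w\mapsto w(\cdot,\cdot-\tau)$, $\tau\ge0$, form a continuous semigroup on this space. If the space is nonzero, the generator has an eigenvector, which has the form $e^{\lambda t}\varphi(x)$. Boundedness on $\R_-$ forces $\operatorname{Re}\lambda\ge0$, contradicting stability.
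\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $v=u-\us$ and $b=|\us|+|v|$. Since $\ell\to U$, we have $h(t)/t\to U$. Consequently $\vartheta(0,t)/t\to|U|$ and $\vartheta(0,t)\gtrsim1+t$.

The assumption on $u_0=u(\cdot,0)$ gives $|e^{t\Delta}u_0(\xi)|\lesssim(1+|\xi|+\sqrt t)^{-2}$, and $e^{t\Delta}u_0(\xi)=o(t^{-2})$ when $\xi/t\to U$. Since $(3e\otimes e-I)W=2W$, Lemma \ref{free} yields
\begin{equation}\label{H}
|H|\lesssim\vartheta^{-2},\qquad t^2H(x,t)\to-\frac{W}{4\pi|U|^3}\quad\text{locally uniformly in }x .
\end{equation}
The orbit of $v$ is continuous and convergent, hence precompact, in $L^p\cap C_0$. Therefore $\beta(x,t)\to0$ as $|x|\to\infty$, uniformly in $t$.

\emph{The flux.} Suppose that $|v|\le Nm$ with $m=\vartheta^{-2}+\eta$. Constants below do not depend on $N$ or $\eta$. By \eqref{F} and the boundedness of $v$,
\[
|F|\le2b|v|+|\us|\,|v(0,s)|,\qquad|v(0,s)|\le N\eta+\min\{C,N\vartheta(0,s)^{-2}\}.
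\]
Subadditivity gives $\vartheta(y,s)\le\sigma(y)+\vartheta(0,s)$. Where $\sigma(y)\le\vartheta(0,s)$, it follows that $\vartheta(0,s)^{-2}\le4\vartheta(y,s)^{-2}$. Elsewhere, it follows that $|\us(y)|\lesssim\vartheta(y,s)^{-2}$. Thus
\[
|\us|\,|v(0,s)|\le4N|\us|m+C\vartheta^{-2}\min\{1,N(1+s)^{-2}\}.
\]
So \eqref{hyp} holds with $CN$ in place of $N$, and with $E=CN^{3/4}(1+s)^{-3/2}\vartheta^{-2}$. By \eqref{E},
\begin{equation}\label{IE}
\cI[E]\lesssim N^{3/4}(1+t)^{-1/4}\vartheta^{-2}.
\end{equation}

\emph{Proof of (i).} Let $m_n=\vartheta^{-2}+1/n$ and $N_n=\sup|v|/m_n$, which is finite. If (i) fails, then $N_n\to\infty$. Choose $(x_n,t_n)$ at which $|v|\ge\frac12N_nm_n$. By \eqref{key}, \eqref{H} and \eqref{IE}, there is an $R$ independent of $n$ such that
\[
|v|\le\big(C+CN_n^{3/4}+\tfrac14N_n\big)m_n\qquad\text{for }|x|\ge R .
\]
Hence $|x_n|\le R$ for large $n$. Since $v$ is bounded, $\vartheta(x_n,t_n)\to\infty$, and so $t_n\to\infty$.

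Lemma \ref{limit} now applies with $J=\R$ and $c=0$. Indeed, $F-\cL v=v\otimes v$ and $\|v(t)\|_*\to0$, while $H$ and $\cI[E]$ are $o(N_n)m_n$. The limit belongs to $\cB(\R)$, and it is nonzero by the choice of $(x_n,t_n)$. This contradicts Proposition \ref{liouville}.

\emph{Proof of (ii).} By (i), we can take $\eta=0$ and a fixed $N$. Let $t_n\to\infty$ be arbitrary. Then $t_n^2M_n$ has a positive finite limit, and Lemma \ref{limit} applies by \eqref{H} and \eqref{IE}. Along a subsequence, $t_n^2v(x,t_n+s)$ converges to a solution $w$ of the linearized problem on $\R$, with
\[
|w-c|\lesssim(1+|x|)^{-\kappa},\qquad c=-W/(4\pi|U|^3).
\]
The constant $c$ is itself a solution, so $w-c\in\cB(\R)=\{0\}$. As the sequence $t_n$ was arbitrary, (ii) follows. \qed

\subsection{The memory force on a towed body}

Replace the sphere by a smooth compact body $\mathcal K\subset B$ that contains the origin and has connected exterior $\Omega$. Let it translate with a prescribed continuous velocity $\ell(t)$, equal to $U\ne0$ for large $t$. The fluid equations are unchanged, and $u=\ell$ on $\mathcal K$. Test fields and solutions of the linearized problem now vanish on $\mathcal K$.

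Let $\us$ be a steady flow with velocity $U$ and $|\us|\lesssim\sigma^{-2}$. Denote by $W(t)$ and $W$ the forces that the body exerts on the flows $u$ and $\us$. We allow two kinds of initial state:
\begin{itemize}
\item Start-up: $u_0=o(|x|^{-2})$. In this case put $Q_1=0$.
\item Change of speed: $u_0=\us_1+o(|x|^{-2})$, where $\us_1$ is another such steady flow, with force $W_1$ and with velocity $U_1$ a positive multiple of $U$. In this case put $Q_1=W_1/|U_1|$.
\end{itemize}

\begin{theorem}\label{towed}
Assume (H2) for the towed problem, and suppose that a solution $u\in C([0,\infty);L^p\cap C_0)$ converges to $\us$ in $L^p\cap C_0$ for some $p\in(2,3)$. Put
\[
c=\frac{(3e\otimes e-I)\,(Q_1-W/|U|)}{8\pi|U|^2}.
\]
Then the linearized problem has exactly one steady solution $\varphi$ for which $\varphi-c$ decays algebraically. As $t\to\infty$,
\[
t^2(u(t)-\us)\to\varphi\ \text{ locally uniformly},\qquad t^2\int_t^{t+1}(W(s)-W)\,ds\to W_\varphi,
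\]
where $W_\varphi$ is the force that the body exerts on the linearized flow $\varphi$.
\end{theorem}
\begin{proof}
Lemma \ref{free} uses only test fields that are constant near the body, and Lemma \ref{far} uses only test fields that vanish there. Both remain valid. Lemma \ref{near} is needed only at large times, when $v=0$ on $\mathcal K$. Its proof applies with $T(t)$ the Stokes semigroup, for which the statements of Theorem \ref{semi} are classical \cite{Iwa}.

The proof of Theorem \ref{main} therefore applies up to its last step, with $t^2H\to c$. Every sequence $t_n^2v(x,t_n+s)$ has a subsequence converging to a solution $w$ of the linearized problem on $\R$ with $|w-c|\lesssim(1+|x|)^{-\kappa}$. Two solutions that tend algebraically to $c$ differ by an element of $\cB(\R)=\{0\}$. Hence $w$ is unique. It coincides with its time shifts, so it is a steady solution $\varphi$.

For $k\in\R^3$, let $\zeta$ be a smooth solenoidal field of compact support, equal to $k$ near $\mathcal K$. For large $t$, the momentum balance is
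\[
(W(t)-W)\cdot k=\frac d{dt}\int_\Omega v\cdot\zeta-\int_\Omega v\cdot\Delta\zeta-\int_\Omega(F-v\otimes U):\nabla\zeta .
\]
Integrate over $[t,t+1]$ and multiply by $t^2$. The first term tends to zero. The others tend to $-\int_\Omega\varphi\cdot\Delta\zeta-\int_\Omega(\cL\varphi-\varphi\otimes U):\nabla\zeta$, which is $W_\varphi\cdot k$.
\end{proof}

Thus the memory force is asymptotically the steady linear response to a uniform stream $c/t^2$, as proposed in \cite{LM}. As a check, take a sphere started from rest at small speed and insert Stokes' law $W\approx6\pi U$. The relative size of the stream is then $3/(2|U|^3t^2)$, which is the tail in Sano's formula \cite{Sano}.

\section{Global existence and convergence}

We return to the free sphere and produce motions that satisfy the hypotheses of Theorem \ref{main}. In this section we use $p=8/3$ in $\|\cdot\|_*$ and in Lemmas \ref{far}--\ref{limit}. For $v\in X^{8/3}$, let $\|v\|_Y=\|v\|_{8/3}+\|\nabla v\|_8$. Note that $\|v\|_*\lesssim\|v\|_Y$.

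\begin{theorem}\label{global}
Fix $\varrho>0$.
\begin{enumerate}
\item[(i)] Let $\us$ be a stable steady fall, of any size. If $\|u_0-\us\|_Y$ is small enough, then \eqref{NS} has a unique mild solution in $C([0,\infty);L^{8/3}\cap C_0)$. It converges to $\us$ in $L^q\cap C_0$ for every $q>8/3$.
\item[(ii)] There is $\delta_0>0$ such that, for $0<|W|\le\delta_0$, a stable steady fall exists and the conclusion of (i) holds for all data with $\|u_0\|_Y\le\delta_0$.
\end{enumerate}
\end{theorem}

Compactly supported fields are dense for $\|\cdot\|_Y$, so the neighborhood in (i) contains data to which Theorem \ref{main} applies. Taking $u_0=0$ in (ii) gives the following.

\begin{cor}\label{rest}
A sphere with $0<|W|\le\delta_0$, released from rest in a fluid at rest, moves for all time and obeys \eqref{law}.
\end{cor}

\subsection{A uniform stability estimate}

\begin{prop}\label{stab}
Let $\us$ be a stable steady fall or the rest state. There are $\delta,C>0$ with the following property. If $\tilde u$ is a steady fall, for any weight, with $\|\tilde u-\us\|_*\le\delta$, and if $\|v_0\|_Y\le\delta$, then the perturbation $v$ of $\tilde u$ with initial value $v_0$ is global, and
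\[
Z(t):=\|v(t)\|_{8/3}+(1+\sqrt t)^{9/8}\|v(t)\|_\infty\le C\|v_0\|_Y .
\]
\end{prop}
\begin{proof}
We have $T(t)v_0=v_0-\int_0^tS(s)(2\mathbb Dv_0)\,ds$. By \eqref{S}, this is continuous in $L^{8/3}\cap C_0$ and locally bounded there by a multiple of $\|v_0\|_Y$. Also, $S(t)$ has norm $O(t^{-11/16})$ for $\|\cdot\|_*$. The contraction principle applied to \eqref{duh} gives a unique local solution, which continues while $\|v\|_*$ stays bounded. As long as $\|v\|_*\le1$, the singular Gronwall inequality gives
\begin{equation}\label{gron}
\|v(t)\|_*\le C_\tau\|v_0\|_Y\qquad(t\le\tau).
\end{equation}

Suppose the proposition fails. Then there are steady falls $\tilde u_n$ with $\|\tilde u_n-\us\|_*\to0$, and perturbations $v_n$ with $0<\epsilon_n=\|v_n(\cdot,0)\|_Y\le n^{-2}$, such that $Z_n$ reaches $n\epsilon_n$ at a first time $\tau_n$. On $[0,\tau_n]$ put
\[
m=(1+\sqrt t)^{-9/8},\qquad N_n=\sup|v_n|/m,\qquad b_n=|\tilde u_n|+|v_n| .
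\]
Then $\|b_n-|\us|\|_*\to0$ uniformly in time, and \eqref{hyp} holds with $N=CN_n$ and $E=0$. The heat kernel bound from $L^{8/3}$ to $L^\infty$ gives $|H_n|\lesssim\epsilon_nm$.

Take the $L^{8/3}$ norm in \eqref{rep}. The kernel $d^{-4}$ has spatial $L^1$ norm $C(t-s)^{-1/2}$, and $\|(1+d_s)^{-3}\|_{8/3}\lesssim(1+t-s)^{-15/16}$. Hence
\[
\|v_n(t)\|_{8/3}\lesssim\epsilon_n+N_n+N_n\int_0^t\frac{(t-s)^{-1/2}+(1+t-s)^{-15/16}}{(1+s)^{9/16}}\,ds\lesssim\epsilon_n+N_n .
\]
Since $Z_n(\tau_n)=n\epsilon_n$, it follows that $N_n/\epsilon_n\to\infty$.

Choose $(x_n,t_n)$ with $t_n\le\tau_n$ at which $|v_n|=N_nm$. The points $x_n$ are bounded by \eqref{key} and \eqref{tail}, and $t_n\to\infty$ by \eqref{gron}. Lemma \ref{limit}, with $J=\R_-$ and $c=0$, yields a nonzero element of $\cB(\R_-)$. This contradicts Proposition \ref{liouville}.
\end{proof}

Part (i) of Theorem \ref{global} follows by taking $\tilde u=\us$ and interpolating.

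\subsection{Small net weight}

We recall the theory of slow steady flow past a nonrotating sphere. For small $U\ne0$ there is a unique steady flow $\us_U$ that has finite Dirichlet integral, equals $U$ on $\overline B$ and vanishes at infinity. It satisfies the wake bound and the energy equality \cite{Finn}, \cite[Chapter X]{Gal}. By \cite{Tak1},
\[
\|\us_U\|_{8/3}+\|\nabla\us_U\|_2\lesssim|U|^{1/2}.
\]
Interior and boundary regularity, applied on unit balls and summed, then give $\|\us_U\|_Y\to0$ as $U\to0$.

By uniqueness, $\us_U$ is invariant under the rotations and reflections that fix $U$. The torque therefore vanishes, and the force $W(U)$ exerted on the fluid is parallel to $U$. Thus $\us_U$ is a steady fall with net weight $W(U)$. The energy equality gives $W(U)\cdot U>0$. Uniqueness and local compactness show that $W(U)$ is continuous and tends to $0$ with $U$. By the intermediate value theorem, every small $W\ne0$ equals $W(U)$ for a small $U$.

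These steady falls are stable when $U$ is small. If not, there are $U_n\to0$ and nonzero elements $w_n$ of the corresponding spaces $\cB(\R_-)$. After normalizing and shifting time, $\sup|w_n|\le1$ and $\|w_n(\cdot,0)\|_\infty\ge\frac12$. As in Proposition \ref{liouville}, estimate \eqref{key} with $m=1$ gives
\[
|w_n(x,t)|\lesssim|x|^{-\kappa}+\|\us_{U_n}\|_*\qquad(|x|\ge3),
\]
uniformly in $n$. By Lemma \ref{near}, a subsequence converges to a nonzero element of $\cB(\R_-)$ for the rest state. This contradicts Proposition \ref{liouville}.

Finally, apply Proposition \ref{stab} with $\us=0$, $\tilde u=\us_U$ and $v_0=u_0-\us_U$. This proves part (ii) of Theorem \ref{global}. \qed

\section{Summary and discussion}

Algebraic relaxation, established in \cite{PFH} for the MR equation, also occurs for a sphere settling in a Navier--Stokes fluid. The exponent, however, is $2$ and not $1/2$. The coefficient is determined by the net weight, the terminal velocity and the fluid density, and viscosity enters only through $U$. One consequence of \eqref{law} is that $h(t)-Ut$ has a finite limit. In the MR equation, the corresponding lag grows like $\sqrt t$. By Corollary \ref{rest}, this discrepancy is present at arbitrarily small nonzero Reynolds number.

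At large Reynolds number our results are conditional, since we do not determine the weights for which (H2) or stability holds. The compactness argument gives no rate for the remainder in \eqref{law}, and it does not describe the crossover from the Basset regime. Oblique falls, which come in families under rotation about the vertical, are not covered. Neither are bodies that stop or reverse, for which \cite{LM} predicts a different exponent.

\appendix

\section{Proof of Lemma \ref{far}}\label{appfar}

\subsection{The representation formula}

Let $g_t$ be the heat kernel and let $\Gamma(\cdot,t)=g_tI+\nabla^2\big(g_t*\frac1{4\pi|x|}\big)$ be the Stokes kernel. It is symmetric and solenoidal, solves the heat equation, and satisfies the classical bounds
\begin{equation}\label{Gamma}
|\nabla^j\Gamma(x,t)|\lesssim(|x|+\sqrt t)^{-3-j}.
\end{equation}
For solenoidal $w\in L^r$ we have $\Gamma(t)*w=e^{t\Delta}w$.

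Fix $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_{3/2}$. A continuous solenoidal field $w$ on $B_2$ is the curl of $\Psi(y)=\int_0^1\theta\,w(\theta y)\times y\,d\theta$. Put
\[
\cC w=\nabla\times(\chi\Psi)=\chi w+\nabla\chi\times\Psi .
\]
Then $\cC w$ is solenoidal, is supported in $B_2$, equals $w$ on $B_{3/2}$, and satisfies $\|\cC w\|_{C^j}\lesssim\|w\|_{C^j(B_2)}$.

Fix $(x,t)$ with $|x|\ge3$ and a unit vector $k$. The field
\[
\Phi(y,s)=\Gamma(x+h(t)-h(s)-y,\,t-s)\,k
\]
is annihilated by $\mathcal P=\partial_s+\Delta_y-\ell\cdot\nabla_y$. The test field $\Phi-\cC\Phi$ vanishes near $\overline B$, so \eqref{weak} gives
\[
\frac d{ds}\int v\cdot(\Phi-\cC\Phi)=\int F:\nabla\Phi-\int F:\nabla\cC\Phi-\int v\cdot\mathcal P\cC\Phi .
\]
Since $|\ell|\le K$,
\begin{equation}\label{dist}
|x-y|\le d+Kd^2 .
\end{equation}
For $|y|\le2$ this implies $d\gtrsim1$, hence $d\gtrsim1+d_s$. By \eqref{Gamma}, the fields $\cC\Phi$, $\nabla\cC\Phi$ and $\mathcal P\cC\Phi$ are $O((1+d_s)^{-3})$. The integral $\int v\cdot\Phi$ equals $k\cdot H(x,t)$ at $s=0$ and tends to $k\cdot v(x,t)$ as $s\uparrow t$. Integration in $s$ proves \eqref{rep}.

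\subsection{Averages of the weights}

The estimates needed for $m$ are additive. It therefore suffices to treat $m=\Theta^{-\alpha}$, where $(\Theta,\alpha)$ is $(\vartheta,2)$, $(1+\sqrt t,9/8)$ or $(1+\sqrt t,0)$. In each case $\Theta\ge1+\sqrt t$ and $|\Theta(x,t)-\Theta(y,s)|\le2d$. Hence
\begin{equation}\label{slow}
m(y,s)\lesssim(1+d)^2m(x,t),\qquad m(y,s)\lesssim m(x,t)\ \text{ if }d\le\tfrac14\Theta(x,t).
\end{equation}
Let $Q_r=\{(y,s):0\le s\le t,\ d\le r\}$. We claim that, for all $r>0$,
\begin{align}
\|m\|_{L^{p'}(Q_r)}&\lesssim r^{5/p'}m(x,t),\label{avg}\\
\int_{\{y:\,d\le r\}}\vartheta(y,s)^{-2}dy&\lesssim r^3\log(2+r)\,\vartheta(x,t)^{-2}\qquad(0\le s\le t).\label{slice}
\end{align}
For $r\le\Theta(x,t)/4$, both follow from \eqref{slow}.

Let $r>\Theta(x,t)/4$. In the variable $\xi=y+h(s)$, the set $Q_r$ lies in the product of a ball of radius $r$ and a time interval of length at most $r^2$. Also $\vartheta(y,s)\ge1+|\xi_\perp|+\sqrt s$, where $\xi_\perp$ is the component orthogonal to $e$. Since $2p'<4$, monotone rearrangement gives
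\[
\int_{Q_r}\vartheta^{-2p'}\lesssim r\int_0^{r^2}\!\!\int_{|\xi_\perp|\le r}(|\xi_\perp|+\sqrt s)^{-2p'}d\xi_\perp\,ds\lesssim r^{5-2p'}.
\]
Likewise $\int_{Q_r}s^{-9p'/16}\lesssim r^{5-9p'/8}$, because $p'\le8/5$. As $r^{-\alpha}\lesssim m(x,t)$, this proves \eqref{avg}. The left side of \eqref{slice} is at most $Cr\int_{|\xi_\perp|\le r}(1+|\xi_\perp|)^{-2}d\xi_\perp\lesssim r\log(2+r)$, which proves \eqref{slice}.

\subsection{The weighted estimates}

Put $\Lambda=c_K|x|^{1/2}$. By \eqref{dist}, we can choose $c_K$ so small that $d\le\Lambda$ implies $|y|\ge|x|/2$ and $t-s\le|x|$. Split $\cI[bm]$ into the shells $r/2<d\le r$, with $r=2^j\Lambda$ and $j\in\mathbb Z$. We have
\[
\|b\|_{L^p(Q_r)}\lesssim K_r\min\{r^{5/p},r^{2/p}\},
\]
where $K_r=\beta(x,t)$ for $r\le\Lambda$ and $K_r=K$ otherwise. By H\"older's inequality and \eqref{avg}, a shell contributes at most $CK_r\min\{r,r^{1-3/p}\}\,m(x,t)$. Since $p<3$, summation gives
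\[
\cI[bm]\lesssim\big(\beta+|x|^{-\kappa}\big)m .
\]

Next, $\mu(s)\lesssim Nm(0,s)$, and \eqref{dist} gives $1+d_s\gtrsim|x|^{1/2}+\sqrt{t-s}$. By \eqref{slow}, the last two terms of \eqref{rep} are $O(Nm(x,t)|x|^{-1/2})$. In the time integral of \eqref{rep}, the times with $d_s\le\Theta(x,t)/4$ contribute at most
\[
CNm(x,t)\int_0^\infty(|x|^{1/2}+\sqrt\tau)^{-3}d\tau\lesssim Nm(x,t)|x|^{-1/2}.
\]
The other times contribute at most
\[
CN|x|^{-1/4}\,\Theta(x,t)^{-5/2}\int_0^t(1+\sqrt s)^{-\alpha}ds\lesssim N|x|^{-1/4}\,\Theta(x,t)^{-\alpha}.
\]
This proves \eqref{key}.

For \eqref{E}, use dyadic shells and \eqref{slice}. The shell of radius $r$ contributes at most
\[
C\vartheta(x,t)^{-2}\,r^{-1}\log(2+r)\int_{(t-r^2)_+}^t(1+s)^{-3/2}ds .
\]
The last integral is $O(r^2(1+t)^{-3/2})$ if $r^2\le(1+t)/2$, and $O(1)$ otherwise. The sum is therefore at most $C\vartheta^{-2}(1+t)^{-1/2}\log(2+t)$. \qed

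\section{Proof of Lemma \ref{near}}\label{appnear}

Let $G=F-v\otimes\ell$, $t_1=t_0-2$ and $M=Nm(0,t_0)$. By \eqref{slow}, and by \eqref{slice} summed over dyadic radii,
\begin{equation}\label{M}
\sup_{B_{R+3}}(|v|+|G|)+\int\frac{|v|+|G|}{(1+|y|)^4}\,dy\lesssim M\qquad\text{at all times in }[t_1,t_0].
\end{equation}
Define $\cC_R$ like $\cC$, with a cutoff equal to $1$ on $B_{R+2}$ and supported in $B_{R+3}$. Put $v^{\rm far}=v(t_1)-\cC_Rv(t_1)$ and $G^{\rm far}=G\,\mathbf 1_{|y|>R+2}$. Let
\[
V(t)=e^{(t-t_1)\Delta}v^{\rm far}-\int_{t_1}^t\Gamma(t-s)*\operatorname{div}G^{\rm far}(s)\,ds
\]
be the whole-space Stokes flow with these data. It is bounded in the same space $L^r$ as $v$ and $G$. The data vanish on $B_{R+2}$. Therefore \eqref{Gamma} and \eqref{M} show that $V$, $\partial_tV$ and their spatial derivatives of any fixed order are $O(M)$ on $B_{R+1}\times[t_1,t_0]$.

The field $V-\cC V$ vanishes near $\overline B$. Hence $z=v-(V-\cC V)$ takes values in $X^r$ and satisfies
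\[
\frac d{dt}(z,\phi)+\mathfrak a(z,\phi)=\int_\Omega(G-G^{\rm far}):\nabla\phi+\int_{\R^3}(\partial_t-\Delta)\cC V\cdot\phi,\qquad z(t_1)=\cC_Rv(t_1).
\]
All data here are supported in $B_{R+3}$ and are $O(M)$. By duality, the last integral equals $(f,\phi)$ for some $f(t)\in X^8$ with $\|f\|_8\lesssim M$. Testing with the semigroup, we obtain
\[
z(t)=T(t-t_1)z(t_1)+\int_{t_1}^t\big[S(t-s)(G-G^{\rm far})(s)+T(t-s)f(s)\big]ds .
\]
By \eqref{S}, the kernels are $O((t-s)^{-13/16})$ from $L^8$ to $C^{1/4}$, which gives the spatial bound. From $L^8$ to $L^\infty$ they are $O((t-s)^{-11/16})$, with time derivatives $O((t-s)^{-27/16})$. This gives a $C^{5/16}$ bound in time for the integral. The first term is Lipschitz in time, with values in $C^{1/4}$, for $t\ge t_1+1$. Adding back $V-\cC V$ completes the proof. \qed

\section{Proof of Lemma \ref{free}}\label{appfree}

Subadditivity gives $\sigma(x)\le\sigma(x+\tau U)+\sigma(-\tau U)\lesssim1+|x+\tau U|+\sqrt\tau$. Also $|x+\tau U|\ge\big|x\cdot e+\tau|U|\big|$. Hence, for $\Lambda\ge1$ and $j>1$,
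\begin{equation}\label{line}
\int_0^\infty(\Lambda+|x+\tau U|+\sqrt\tau)^{-j}d\tau\lesssim(\Lambda+\sigma(x))^{1-j}.
\end{equation}

\subsection{The far field of the steady flow}

We first show that
\begin{equation}\label{exp}
\us=\mathcal E+O(\sigma^{-5/2}),\qquad\mathcal E(x)=\int_1^\infty\Gamma(x+\tau U,\tau)W\,d\tau .
\end{equation}
Expansions of this kind are classical \cite{BV}. We include a proof of the form we need.

Both $\us$ and $\mathcal E$ are bounded, so let $|x|\ge3$. Put $\Phi(y)=\Gamma(x+\tau U-y,\tau)k$ and $d=|x+\tau U-y|+\sqrt\tau$. Test the steady equation with $\Phi-\cC(\Phi-\Phi(0))$, which equals the constant $\Phi(0)$ near $\overline B$. The result is
\[
-\int\us\cdot(\Delta-U\cdot\nabla)\Phi=W\cdot\Phi(0)+\int\us\otimes\us:\nabla\Phi+O\big(\|\nabla\Phi\|_{C^1(B_2)}\big).
\]
The left side equals $-\frac d{d\tau}\int\us\cdot\Phi$, and its integral over $\tau>0$ is $k\cdot\us(x)$. By \eqref{Gamma} and \eqref{line}, the error term integrates to $O(\sigma^{-3})$. So does $W\cdot\Phi(0)$ over $0<\tau<1$. It remains to bound $\iint d^{-4}\sigma(y)^{-4}dy\,d\tau$.

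We have $\sigma(x)\le\sigma(y)+C(1+d)$. At each point, therefore, either $\sigma(y)\gtrsim\sigma(x)$, or $d\ge1$ and $d\gtrsim\sigma(x)$. Fix $q\in(8/3,3)$, so that $\sigma^{-3/2}\in L^q\cap L^\infty$. The first region contributes at most
\[
C\sigma(x)^{-5/2}\iint\frac{dy\,d\tau}{d^4\sigma(y)^{3/2}}\lesssim\sigma(x)^{-5/2}\int_0^\infty\min\{\tau^{-\frac12},\tau^{-\frac12-\frac3{2q}}\}\,d\tau\lesssim\sigma(x)^{-5/2}.
\]
By \eqref{line}, the second region contributes at most
\[
C\sigma(x)^{-5/2}\iint\frac{dy\,d\tau}{(1+d)^{3/2}\sigma(y)^4}\lesssim\sigma(x)^{-5/2}\int\frac{dy}{\sigma(x-y)^{1/2}\sigma(y)^4}.
\]
The last integral is bounded, since $\sigma^{-1/2}\in L^9$ and $\sigma^{-4}\in L^{9/8}$. This proves \eqref{exp}.

\subsection{The heat evolution}

By the semigroup property,
\[
e^{t\Delta}\mathcal E(\xi)=\int_1^\infty\Gamma(\xi+\tau U,t+\tau)W\,d\tau .
\]
This is $O((\sigma(\xi)+\sqrt t)^{-2})$, by \eqref{Gamma} and \eqref{line} with $\Lambda=1+\sqrt t$. Now substitute $\tau=t\theta$. Use $\Gamma(\lambda x,\lambda^2t)=\lambda^{-3}\Gamma(x,t)$ and $\Gamma(re,0^+)=(3e\otimes e-I)/(4\pi r^3)$. If $\xi/t\to\gamma e$, dominated convergence gives
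\[
t^2e^{t\Delta}\mathcal E(\xi)=\int_{1/t}^\infty\Gamma\Big(\frac\xi t+\theta U,\frac{1+\theta}t\Big)W\,d\theta\ \longrightarrow\ \int_0^\infty\frac{(3e\otimes e-I)W}{4\pi(\gamma+\theta|U|)^3}\,d\theta=\frac{(3e\otimes e-I)W}{8\pi|U|\gamma^2}.
\]

For the remainder, $\sigma^{-5/2}\le(1+|\xi_\perp|)^{-5/2}$ is integrable across the wake, so $e^{t\Delta}\sigma^{-5/2}\lesssim t^{-1}$. Splitting the Gaussian integral at distance $\sigma(\xi)/4$ from $\xi$, we also get, for some $c_0>0$,
\[
e^{t\Delta}\sigma^{-5/2}(\xi)\lesssim\sigma(\xi)^{-5/2}+t^{-1}e^{-c_0\sigma(\xi)^2/t}.
\]
Together these bounds give $e^{t\Delta}\sigma^{-5/2}\lesssim(\sigma+\sqrt t)^{-2}$. When $\xi/t\to\gamma e$, we have $\sigma(\xi)\gtrsim t$, and the second bound is $o(t^{-2})$. \qed

\end{document}
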